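\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sR}{{}^*\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\operatorname{st}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\B}{\mathcal{B}}

\begin{document}
\title{Only lines attain the o-minimal Szemer\'edi--Trotter bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V\subset\R^2\times\R^2$ be definable in an o-minimal expansion of the real field and contain no product of two infinite sets. It is known that $V$ has $O(n^{4/3})$ incidences on sets of size $n$. We prove that this order is attained if and only if an open piece of $V$ is, in suitable coordinates, the incidence relation of points and lines. In every other case the bound improves to $O(n^{4/3}/(\log\log n)^c)$, uniformly in definable families. The main ingredient is a rigidity theorem for configurations with $n^{4/3-o(1)}$ incidences. It also shows that such a configuration of lines has a large part with algebraic coordinates.
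\end{abstract}
\maketitle

\section{Introduction}

Szemer\'edi and Trotter \cite{ST} proved that $m$ points and $n$ lines in the real plane have $O((mn)^{2/3}+m+n)$ incidences, and integer grids show that this order is correct. The upper bound does not depend on straightness. It holds for unit circles \cite{SST}, for semi-algebraic relations \cite{FPSSZ}, and in every o-minimal structure.

Fix an o-minimal expansion of the real field (see \cite{Dries}), and put $E=\R^2$. A \emph{product} is a set $\alpha\times\beta$ with $\alpha,\beta\subset E$ infinite and definable. For $V\subset E\times E$ and finite $P,Q\subset E$ with $m=\card(P)$ and $n=\card(Q)$, we write
\[
I=\card(V\cap(P\times Q)),\qquad D=\frac{I}{m+n},\qquad R=\frac{I}{(mn)^{2/3}}.
\]
We call $D$ the \emph{degree} and $R$ the \emph{ratio} of the pair $(P,Q)$.

\begin{theorem}[Basu--Raz \cite{BR}; Chernikov--Galvin--Starchenko \cite{CGS}]\label{thm:BR}
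If a definable set $V\subset E\times E$ contains no product, then $I=O((mn)^{2/3}+m+n)$.
\end{theorem}

The question left open is for which $V$ this bound is tight. Tight examples include translates of a parabola \cite{Valtr} and of three transcendental curves \cite{SS}, and pairs of orthogonal unit vectors in $\R^3$ \cite{EHP}. Each of them is the relation of points and lines in disguise. In the other direction, attention has centred on unit circles. Pach, Raz and Solymosi \cite{PRS} reduced a logarithmic saving for these to a conjecture on rigid frameworks, and a recent preprint of OpenAI \cite{OAI} gives a power saving. In this paper we answer the question for every definable $V$.

\subsection{Main Results}

\begin{definition}
The set $V$ is \emph{somewhere flat} if there are open sets $U,U'\subset E$, with $C^1$ coordinates $(x,y)$ and $(s,b)$, such that $V\cap(U\times U')$ is nonempty and is given by $y+b=xs$.
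\end{definition}

\begin{theorem}\label{thm:main}
For every definable $V\subset E\times E$ one of the following holds.
\begin{enumerate}[(i)]
\item There are $c,D_0>0$ such that all finite $P,Q\subset E$ with $D\ge D_0$ satisfy
\[
I\le\frac{(mn)^{2/3}}{(\log\log D)^{c}}.
\]
In particular, $I=O(N^{4/3}/(\log\log N)^c)$ when $m,n\le N$.
\item $V$ contains a product.
\item $V$ is somewhere flat.
\end{enumerate}
The same $c$ and $D_0$ serve for all members of a definable family for which \textup{(ii)} and \textup{(iii)} fail.
\end{theorem}

\begin{remark}
Case (i) excludes the other two. In case (iii), the grid $1\le x,s\le k$, $|y|,|b|\le k^2$ can be scaled into $U\times U'$, and it has $\Omega(N^{4/3})$ incidences. Flatness can be tested by computing two classical invariants (Section \ref{sec:curv}).
\end{remark}

The following consequences are derived in Section \ref{sec:proofs}.

\begin{corollary}\label{cor:norm}
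Consider a definable strictly convex norm on $\R^2$. Suppose its unit circle contains an affine image of an arc of one of the curves
\[
y=x^2,\qquad y=e^x,\qquad e^x+e^y=1,\qquad y=\log\cos x.
\]
Then the maximum number of unit distances among $N$ points is $\Theta(N^{4/3})$. Otherwise it is $O(N^{4/3}/(\log\log N)^c)$ for some $c>0$.
\end{corollary}

The lower bound is due to Valtr \cite{Valtr} and to Solymosi and Szab\'o \cite{SS}.

\begin{corollary}\label{cor:sphere}
There is an absolute $c>0$ such that, among $N$ points of the unit sphere, every distance other than $\pi/2$ occurs $O(N^{4/3}/(\log\log N)^c)$ times. The same holds for every distance in the hyperbolic plane.
\end{corollary}

The distance $\pi/2$ can occur $\Omega(N^{4/3})$ times \cite{EHP}.

The rigidity behind Theorem \ref{thm:main} persists under a polynomial loss in the number of incidences. For lines this gives the following result. Extremal examples over number fields were given in \cite{GS}, and other structural results appear in \cite{KS}.

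\begin{theorem}\label{thm:lines}
For every $\eps>0$ there are $c,D_0>0$ with the following property. Every configuration of points and lines in $\R^2$ with $D\ge D_0$ and $I\ge D^{-c}(mn)^{2/3}$ has a subconfiguration with at least $D^{-\eps}I$ incidences that is projectively equivalent to one with algebraic coordinates.
\end{theorem}

\begin{remark}
The constants are ineffective, and we do not obtain a power saving in Theorem \ref{thm:main}. For the Euclidean norm, Corollary \ref{cor:norm} is weaker than \cite{OAI}, which we do not use.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
Suppose that the bound in (i) fails. The main step (Section \ref{sec:equi}) shows that every nearly extremal configuration has a large part which is \emph{equidistributed}, in coordinates where the curves are almost straight. A priori the points could be spread over arbitrarily many scales, or crowd towards a singular locus. We therefore build the coordinates by counting curves, and compare them with differentiable coordinates through the sign of the curvature of a $3$-web.

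Next we cut out a very small nearly extremal subconfiguration. Its curves are so close to lines that its incidence graph is also realized exactly by lines. The difference of the two realizations solves a linear system with the curvature of $V$ on the right-hand side. In Section \ref{sec:rigid} we show that a solution of this system on an equidistributed configuration comes from a solution of the corresponding differential equation. This forces the curvature to vanish.

The idea of cutting twice and studying the rigidity of the small pieces is taken from Pach, Raz and Solymosi \cite{PRS}. Web curvature was used in a related setting by Raz and Zahl \cite{RZ}. Our anisotropic boxes are those of the theory of Radon-like transforms \cite{TW}.

\section{Preliminaries}

Elements of $V$ are called \emph{flags}. In a flag $(p,q)$ we call $p$ a point, and $q$ a curve through $p$. \emph{Smooth} means $C^M$ for a large fixed $M$. We let $M$ decrease by a bounded amount at each of the finitely many steps where derivatives are lost.

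\subsection{Definable families}
We use two facts from \cite{CGS}. First, in a definable family, containing a product is equivalent to containing a complete bipartite graph $K_{k,k}$ for some fixed $k$, and the constant in Theorem \ref{thm:BR} is uniform. The second is the \emph{cutting lemma}. Given $n$ members of a definable family of subsets of $E$ and $1<r<n$, one can cover $E$ by $O(r^2)$ sets, each crossed by at most $n/r$ members. A member \emph{crosses} a set if it meets the set without containing it.

A \emph{regular piece} of $V$ is a cell in $V$ that is the graph of a smooth function $b=u(x,y,a)$ with $u_y\neq0$ and $\partial_a(u_x/u_y)\ne0$. Here $p=(x,y)$ and $q=(a,b)$.

\begin{lemma}\label{lem:pieces}
Suppose $V$ contains no product. Then a definable subset of $V$ of dimension at most two has $O(m+n)$ flags in $P\times Q$. Moreover, $V$ is the union of such a subset and finitely many regular pieces.
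\end{lemma}

\begin{proof}
Let $W\subset V$ have dimension at most two. There are $O(m+n)$ flags lying in a finite fiber of one of the two projections of $W$. The others lie in $\alpha\times\beta$, where $\alpha$ and $\beta$ have dimension at most one. They form a set of dimension at most one, since a two-dimensional subset of $\alpha\times\beta$ contains a product. Such a set has only finitely many infinite fibers, so it also contributes $O(m+n)$.

A cell of dimension at least three which is not a graph over $(x,y,a)$ contains a product. So does the graph of $u$ if $u_y$ or $\partial_a(u_x/u_y)$ vanishes on an open set, because the level curves of $u(\cdot,a)$ are then locally independent of $a$. Now apply smooth cell decomposition.
\end{proof}

\subsection{Curvature}\label{sec:curv}
The curves of a regular piece are the solutions of an equation $y''=F(x,y,y')$, and $(x,y,z)$ with $z=y'$ are coordinates on the piece. The vector field $L=\partial_x+z\partial_y+F\partial_z$ is tangent to the fibers $q=\mathrm{const}$, and $\partial_z$ is tangent to the fibers $p=\mathrm{const}$. Put $A_1=\partial_z^4F$. Let $A_2$ be the same quantity with the two planes exchanged, and put $\omega=|A_1|+|A_2|$. These functions are definable. The next proposition collects results of Tresse \cite{Tresse} and Cartan \cite{Cartan}; see \cite[\S3]{NS} for an account which includes duality.

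\begin{proposition}\label{prop:cartan}
\begin{enumerate}[(a)]
\item $A_1$ and $A_2$ are components of tensors. When the vector fields along the two families of fibers are multiplied by $\lambda_1$ and $\lambda_2$, these components are multiplied by $\lambda_1\lambda_2^3$ and $\lambda_1^3\lambda_2$. In the frame $L,\partial_z$, the second is a polynomial in $z$ and the derivatives of $F$ which vanishes for $F=0$.
\item Fix an incident point $o$ and line $\ell$ of the projective plane. There is an $\mathfrak{sl}_3$-valued $1$-form $\Omega$, with coefficients polynomial in $z$ and the derivatives of $F$, such that $\Omega(\partial_z)$ stabilizes $o$, $\Omega(L)$ stabilizes $\ell$, and $d\Omega+\Omega\wedge\Omega$ is a linear differential expression in $A_1,A_2$. For $F=0$ we have $\Omega=g_0^{-1}dg_0$, where $g_0(x,y,z)$ takes $(o,\ell)$ to the point $(x,y)$ and the line of slope $z$ through it.
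\item If $\omega=0$ on an open set, then there the piece is locally given by $y+b=xs$ in suitable coordinates.
\end{enumerate}
\end{proposition}

\subsection{Nonstandard conventions}
We work in an $\aleph_1$-saturated ultrapower $\sR$; see \cite{Goldblatt} for internal sets and Loeb measure. From now on \emph{definable} allows parameters from $\sR$, finite sets are internal and may have infinite cardinality, and $V$ is definable and contains no product. The preceding results transfer.

The notation $O(\cdot)$ refers to a standard constant, $o(1)$ is an infinitesimal, and $\st$ is the standard part. We write $f=O_*(\eps)$ or $f=o_*(1)$ if the bound also holds for the derivatives of $f$ up to order $M$. A \emph{box} is a standard open box.

\begin{lemma}\label{lem:deriv}
On a box, let $x_i=\tau_i(u_i)$, $1\le i\le d$, be coordinates, where the $u_i$ are definable coordinates and each $\tau_i$ has a positive definable derivative. Let $\lambda$ be a product of non-atomic measures in the $x_i$.
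\begin{enumerate}[(a)]
\item If $Y$ is definable, then $\lambda$-almost every point lies in a box contained in $Y$ or disjoint from $Y$.
\item Let $f$ be definable, and suppose that every box of positive measure contains a point where $f=O(\eps)$. Then almost every point lies in a box on which $f=O_*(\eps)$. The same holds for $o(1)$ and $o_*(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary of $Y$ has dimension less than $d$. So it meets $O(r^{d-1})$ cells of any grid with $r$ hyperplanes in each direction (see \cite{Basu}), and the $\tau_i$ take grids to grids. For (a), take cells of equal measure and let $r\to\infty$.

The derivatives of $f$ in the $x_i$ are definable. By (a), near almost every point they are all monotone in each variable, up to order $M$. Almost every point also has boxes of positive measure arbitrarily near it in each orthant. Hence near such a point $f$ lies between two values which are $O(\eps)$. By the mean value theorem each first derivative is then $O(\eps)$ somewhere in every smaller box, and we repeat the argument.
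\end{proof}

\section{Nearly extremal configurations}

A pair $(P,Q)$ is \emph{nearly extremal} if $D$ is infinite and $R\ge D^{-o(1)}$.

\begin{definition}
A pair of infinite degree is \emph{stable} if there is an infinitesimal $\eta>0$ for which the following hold. Call $\theta>0$ \emph{moderate} if $\theta^\eta=1+o(1)$.
\begin{enumerate}
\item Every point lies in at least $I/2m$ flags, and every curve in at least $I/2n$ flags.
\item A subpair of sizes $m',n'$, with $\theta=m'n'/mn$ moderate, has at most $\theta^{2/3-\eta}I$ flags.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:stable}
A nearly extremal pair contains a stable pair with ratio at least $R$ and with at least $D^{-o(1)}I$ flags, for which all moderate numbers are at least $D^{-o(1)}$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:BR}, the subpairs with $m'n'\ge mn/D$ have ratio at most a standard constant $c_0$. Put $w=\max(2,c_0/R)$ and $\eta=(\log w/\log D)^{1/2}$, which is infinitesimal. Among these subpairs, take one maximizing $I'/(m'n')^{2/3-\eta}$, and put $\theta=m'n'/mn$.

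Its ratio $R'$ satisfies $R'\theta^\eta\ge R$. Hence $R'\ge R$, $\theta\ge w^{-1/\eta}=D^{-\eta}$, and $I'\ge\theta^{2/3}I$. A moderate $\theta'$ has $\log(1/\theta')\le1/\eta=o(\log D)$. So subpairs of moderate relative size took part in the maximization, which gives (2). Removing a single vertex gives (1).
\end{proof}

Fix a stable pair. A \emph{scale} is a pair $\alpha,\beta$ of moderate numbers. It determines Loeb measures $\pi,\nu,\mu$ on points, curves and flags: the counting measures divided by $\alpha m$, $\beta n$ and $(\alpha\beta)^{2/3}I$ respectively. By (2), enlarging null sets if necessary,
\begin{equation}\label{eq:main}
\mu(P'\times Q')\le\big(\pi(P')\,\nu(Q')\big)^{2/3}.
\end{equation}
When $\alpha=\beta=1$, the measure $\mu$ is a probability measure. We then write $\mu(P')$ for $\mu(P'\times Q)$, and similarly $\mu(Q')$. By (1) we have $\pi\le2\mu$ and $\nu\le2\mu$, so
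\begin{equation}\label{eq:marg}
\mu(P'\times Q')\le4\big(\mu(P')\,\mu(Q')\big)^{2/3}.
\end{equation}

Call a regular piece \emph{simple} if it has the following three properties.
\begin{itemize}
\item Its domain is $\Delta\times J$, with $\Delta$ open in the plane and $J$ an interval.
\item Each curve $u(\cdot,a)=b$ is a graph over an interval.
\item For $p\ne p'$, the function $a\mapsto u(p',a)-u(p,a)$ has at most one zero, and changes sign there.
\end{itemize}

\begin{lemma}\label{lem:simple}
If $V$ has a nearly extremal pair, then some simple piece of $V$ has a pair of ratio $\Omega(R)$ and degree at least $D^{1-o(1)}$. If $\omega$ vanishes on no open subset of a regular piece, we may also require $\omega\neq0$ everywhere on the simple piece.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:pieces} and \ref{lem:stable}, we may assume that $V$ is a regular piece, with $\omega\ne0$ in the second case, and that the pair is stable. It suffices to keep a set of flags of positive measure. The flags with a given $a$, or a given $x$, are null by Lemma \ref{lem:pieces}.

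The function $u(p,\cdot)$ is defined on an interval. Divide the $a$-axis into $r$ intervals $J_j$ of equal measure. Let $P_j$ consist of the points whose interval has an endpoint in the closure of $J_j$. By \eqref{eq:marg}, the flags with $p\in P_j$ and $a\in J_j$ for some $j$ have measure
\[
O\Big(\sum_j(\mu(P_j)/r)^{2/3}\Big)=O(r^{-1/3}).
\]
So we may assume that the domain is $\Delta\times J$, where $\Delta$ is an open cell $g_-(x)<y<g_+(x)$.

Let $u_\pm(x,a)\in[-\infty,\infty]$ be the limit of $u$ as $y\to g_\pm(x)$. Off a one-dimensional definable set of pairs $(x,a)$, each $u_\pm$ is locally either infinite, or smooth with $\partial_xu_\pm$ of constant sign. This set meets $O(r)$ cells of the $r\times r$ grid whose rows and columns have equal measure. By \eqref{eq:marg} those cells have total measure $O(r^{-1/3})$. Restrict to one of the other cells which has positive measure.

Now $u_\pm$ are monotone in $x$. So the set of $x$ for which $b$ lies between $u_-$ and $u_+$ is an interval. Finally, suppose $u(p,a)=u(p',a)$. Then $p$ and $p'$ are joined by an arc of a curve with parameter $a$. Since $u_x/u_y$ is strictly monotone in $a$, the function $u(\cdot,a')$ is strictly monotone along this arc for $a'\neq a$, in a direction determined by the sign of $a'-a$.
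\end{proof}

\begin{lemma}\label{lem:small}
In a simple piece, let $(P,Q)$ have degree $D$ and ratio at least $K^{-o(1)}$, where $K\le D^{1/10}$ is infinite. Let $f$ be a definable function which is finite on $P$. Then some subpair has $O(K^3)$ vertices and at least $K^{4-o(1)}$ flags, and $f$ varies by $O(K/D)$ on its points.
\end{lemma}

\begin{proof}
Put $S=(mn)^{2/3}$. By Theorem \ref{thm:BR}, both $S/m$ and $S/n$ are $\Omega(D)$. Apply the cutting lemma with $r=S/(nK)$ to the $n$ curves, together with $n$ sets $\{f<t\}$ whose thresholds are equally spaced. After subdividing, we obtain $O(r^2)$ parts of $P$. Each part has at most $m_1=m/r^2$ points and is crossed by at most $n_1=2n/r$ curves, and $f$ varies by $O(1/r)$ on it.

A part with at least two points is contained in at most one curve. Such curves account for at most $m$ flags. The parts with one point account for $O((r^2n)^{2/3}+r^2+n)$ flags. As $r^2/m$, $m/S$ and $n/S$ are all $O(1/K)$, these losses are $O(K^{-2/3}S)=o(I)$. So some part has at least $K^{-o(1)}(m_1n_1)^{2/3}$ flags on the curves crossing it.

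We have $m_1^2/n_1=K^3/2$ and $n_1^2/m_1=\Omega(D^3)$. Repeat the argument with the planes exchanged and $r'=(n_1^2/m_1)^{1/3}/K$. The three corresponding quotients are again $O(1/K)$. The numbers $m_1/r'$ and $n_1/r'^2$ are both of order $K^3$.
\end{proof}

\section{Equidistribution}\label{sec:equi}

A \emph{chart} is a pair of open sets with smooth definable coordinates $(x,y)$ and $(s,b)$ in which $V$ is given by
\[
y+b=xs+\kappa(x,s,b),\qquad\kappa=o_*(1).
\]
Flags have coordinates $(x,s,b)$. Given $y_0+b_0=x_0s_0$ and $\rho>0$, the substitution
\begin{align*}
x&=x_0+\rho x',& y&=y_0+s_0(x-x_0)+\rho^2y',\\
s&=s_0+\rho s',& b&=b_0+x_0(s-s_0)+\rho^2b'
\end{align*}
multiplies $y+b-xs$ by $\rho^2$. We call it a \emph{zoom}. It scales areas in both planes by $\rho^3$, and volumes of sets of flags by $\rho^4$. Put $\B=(-1,1)^3$.

\begin{definition}
A subpair of a stable pair is \emph{uniform with density} $\gamma>0$, for a given chart and scale, if the following holds. The chart covers all finite coordinates, and the images of $\pi,\nu,\mu$ under $\st$ are Lebesgue measure on $\R^2$, Lebesgue measure on $\R^2$, and $\gamma$ times Lebesgue measure on $\R^3$.
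\end{definition}

By \eqref{eq:main}, $\gamma$ is bounded by an absolute constant.

\begin{lemma}\label{lem:blow}
Suppose that, over a box in a chart, the images of $\pi,\nu,\mu$ for some subpair have bounded densities $d_P,d_Q,d_V$. For almost every $v$ with $d_V(v)>0$, the subpair is uniform after a zoom at $v$, with density $d_V/(d_Pd_Q)^{2/3}$ evaluated at $v$.
\end{lemma}

\begin{proof}
Regard all three densities as functions of the flag. Zoomed copies of $\B$ are comparable to the balls of a doubling metric, that of the Heisenberg group. So almost every $v$ is a Lebesgue point of all three functions for these sets. By \eqref{eq:main}, $d_P$ and $d_Q$ are positive at $v$.

Zoom by $\rho$, and multiply $\alpha$ by $\rho^3d_P(v)$ and $\beta$ by $\rho^3d_Q(v)$. Uniformity, and moderateness of $\rho$, amount to countably many internal conditions. Any finitely many of them hold for all small standard $\rho$. Saturation gives the result.
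\end{proof}

\begin{proposition}\label{prop:equi}
A stable pair in a simple piece has a uniform subpair.
\end{proposition}

\begin{proof}
We begin at the scale $\alpha=\beta=1$.

\smallskip
\emph{Step 1: coordinates obtained by counting.}
Let $t(a)\in[0,1]$ be the measure of the flags whose parameter is at most $a$. Then $t$ is uniformly distributed. To each closed dyadic interval $C\subset[0,1]$ there corresponds an interval $J_C\subset J$, and the set $Q_C$ of curves with $a\in J_C$. We choose the endpoints of the $J_C$ consistently.

Let $\varphi_C(p)$ be the internal proportion of flags whose curve $(a,b)$ lies in $Q_C$ and satisfies $b<u(p,a)$. Let $C<C'$ be disjoint. Since the piece is simple,
\begin{equation}\label{eq:mono}
\begin{gathered}
\varphi_C(p')>\varphi_C(p)\ \text{ and }\ \varphi_{C'}(p')>\varphi_{C'}(p)\\
\Longrightarrow\quad u(p',a)>u(p,a)\ \text{ for all $a$ between $J_C$ and $J_{C'}$.}
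\end{gathered}
\end{equation}

Let $\sigma_p$ be the distribution of $t$ over the curves through $p$. It is non-atomic for almost every $p$. Indeed, divide $[0,1]$ into $r$ equal intervals. By \eqref{eq:marg}, the points that give mass at least $\delta$ to a specified interval have measure $O(\delta^{-3}r^{-2})$. Sum over the intervals and let $r\to\infty$.

\smallskip
\noindent\textbf{Claim.} \emph{Let $C,C'$ be disjoint and $\delta>0$ standard. On the points with $\sigma_p(C),\sigma_p(C')\ge\delta$, the image of $\mu$ under $\st(\varphi_C,\varphi_{C'})$ has bounded density.}

\smallskip
Let $Y$ be an internal set of such points, of positive measure, on which both functions vary by at most $\rho$. Write $p\prec p'$ if $u(p,a)<u(p',a)$ throughout $J_C$, and define $\prec'$ likewise using $J_{C'}$. Two distinct points are comparable in at least one of these partial orders. Among five points there is a chain or an antichain of size three for $\prec$, and such an antichain is a chain for $\prec'$. So for one of the orders, say $\prec$, a random triple from $Y$ is increasing with probability at least $1/120$.

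Hence there are $p^\pm\in Y$ such that $Y'=\{p\in Y\mid p^-\prec p\prec p^+\}$ has measure $\Omega(\mu(Y))$. The curves of $Q_C$ through $Y'$ pass between $p^-$ and $p^+$, so they have measure at most $\rho$. Now \eqref{eq:marg} gives $\delta\mu(Y')\le4(\mu(Y')\rho)^{2/3}$. Thus $\mu(Y)=O(\rho^2)$, which proves the claim.

\smallskip
\emph{Step 2: differentiation.}
Choose disjoint intervals $C_-<C_0<C_+$ and an internal set $P^*$ of positive measure on which $\sigma_p$ gives each of them mass bounded below. Put $W=(\varphi_{C_-},\varphi_{C_+})$. For $C\subset C_0$ define
\[
G_C(w)=\sup\{\st\varphi_C(p)\mid p\in P,\ \st W(p)<w\},
\]
with inequality in both coordinates and $\sup\emptyset=0$. By \eqref{eq:mono}, $\st\varphi_C(p)$ lies between $G_C(\st W(p))$ and $G_C(w)$ for every $w>\st W(p)$. The function $G_C$ is monotone in each variable, hence differentiable almost everywhere \cite{CC}. By the claim, the image of $\mu|_{P^*}$ under $\st W$ has bounded density.

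A map takes the points where it is differentiable with zero Jacobian to a null set. So the claim has the following consequence for almost every $p\in P^*$. If $C,C'\subset C_0$ are disjoint and have positive $\sigma_p$-measure, then $\nabla G_C$ and $\nabla G_{C'}$ are linearly independent at $\st W(p)$.

Choose a generic $w_0$ for the image of $\mu|_{P^*}$, and put $g_C=\nabla G_C(w_0)$. Let $\sigma(C)$ be the density at $w_0$ of the image of $\mu|_{P^*\times Q_C}$. Then $\sigma$ is a nonzero measure on $C_0$, and it is an average of measures $\sigma_p$ with the two properties just proved. Hence $\sigma$ is non-atomic, and every interval of positive $\sigma$-measure contains disjoint $C,C'$ with $g_C,g_{C'}$ independent.

By differentiability, Lebesgue's theorem and saturation, there is a moderate infinitesimal $\rho$ with the following properties. Put $Z=(W-w_0)/\rho$ and pass to the scale $\alpha=\rho^2$, $\beta=\rho$.
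\begin{enumerate}[(Z1)]
\item $\varphi_C(p)=G_C(w_0)+\rho\,(g_C\cdot Z(p)+o(1))$ for $C\subset C_0$ and $p\in P$ with $Z(p)$ finite.
\item On $P^*\times Q_{C_0}$, the image of $\mu$ under $(\st Z,t)$ is the product of Lebesgue measure and $\sigma$. The image of $\pi|_{P^*}$ under $\st Z$ has bounded density.
\end{enumerate}
Every point of $\R^2$ is therefore of the form $\st Z(p)$ with $p\in P^*$. The curves of $Q_{C_0}$ through a bounded $Z$-region pass between two such points, by \eqref{eq:mono}. By (Z1) they have finite $\nu$-measure.

Call $C$ \emph{active} if $g_C\ne0$, and let $\theta_C\in[0,\pi/2]$ be the argument of $g_C$. Let $C<C'$ be active. Applying \eqref{eq:mono} to $C_-$ and $C'$ shows that $g_C\cdot h\ge0$ whenever $h_1>0$ and $g_{C'}\cdot h>0$. Hence $\theta_C\le\theta_{C'}$.

For $\sigma$-almost every $t$ there are active intervals arbitrarily near $t$ on both sides. The two one-sided limits of $\theta_C$ agree for all but countably many such $t$. Call these $t$ \emph{regular}, and write $\theta(t)$ for the limit. The function $\theta$ is non-decreasing. Its distribution under $\sigma$ has no atoms, by the independence above. Put $e(t)=(\cos\theta(t),\sin\theta(t))$. If $t(a)=t$ is regular and $Z(p),Z(p')$ are finite, then (Z1) and \eqref{eq:mono} give
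\begin{equation}\label{eq:order}
e(t)\cdot\st(Z(p')-Z(p))>0\quad\Longrightarrow\quad u(p',a)>u(p,a).
\end{equation}

\smallskip
\emph{Step 3: differentiable coordinates.}
Choose regular $t_1<t_3<t_2$ with distinct values of $\theta$ and with $\sigma((t_1,t_2))>0$. Choose $a_i$ with $t(a_i)=t_i$, and put $u_i=u(\cdot,a_i)$. After a linear change of $Z$, the directions $e(t_1),e(t_2),e(t_3)$ are $(1,0),(0,1),(1,1)$. The pair $(u_1,u_2)$ is a system of coordinates on $\Delta$. For $a_1<a<a_2$, the function $u(\cdot,a)$ has positive partial derivatives in these coordinates.

By \eqref{eq:order} there are non-decreasing real-valued functions $\zeta_i$ with $\zeta_i(u_i(p))=\st Z_i(p)$ for $p\in P$ with finite $Z$. Comparing with nearby points of $P^*$ shows that, for $t_1\le t\le t_2$, the implication \eqref{eq:order} holds for all points of $\Delta$ in this range, with $\zeta=(\zeta_1,\zeta_2)$ in place of $\st Z$.

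Put $w=\partial_1u_3/\partial_2u_3$. Take a fine grid in $(u_1,u_2)$ which is equally spaced in $\zeta$. Each cell contains a point of $P^*$. By the grid estimate used in Lemma \ref{lem:deriv}, some cell lies in $\Delta$, and $\partial_1\partial_2\log w$ has constant weak sign on it. Rescale $Z$ so that this cell corresponds to $\zeta\in[-1,1]^2$, and choose $(o_1,o_2)$ with $\zeta=0$. Define
\[
\tau_1(u_1)=\int_{o_1}^{u_1}w(v,o_2)\,dv,\qquad
\tau_2(u_2)=\int_{o_2}^{u_2}\frac{w(o_1,o_2)}{w(o_1,v)}\,dv.
\]
Along a level curve of $u_3$ we have
\[
-\frac{d\tau_2}{d\tau_1}=\frac{w(u_1,u_2)\,w(o_1,o_2)}{w(u_1,o_2)\,w(o_1,u_2)}
=\exp\int_{o_1}^{u_1}\!\!\int_{o_2}^{u_2}\partial_1\partial_2\log w.
\]
Suppose the integrand is nonnegative; the other case is symmetric. Then this quantity is at least $1$ in the first and third quadrants, and at most $1$ in the other two.

For each standard value of $\zeta_i$ fix a value of $u_i$ above it. A closed interval $T$ in one of the four open $\zeta$-half-axes then has a $\tau$-length $\ell(T)$. In the coordinates $\zeta$, the level curves of $u_3$ have slope $-1$. Let $T$ lie in the positive first half-axis and $T'$ in the positive second, with $|T|<|T'|$. Some level curve runs over all of $T$ while staying over $T'$, and so $\ell(T)\le\ell(T')$.

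The other three quadrants give the same comparison from the positive second half-axis to the negative first, from there to the negative second, and from there back to the positive first. Going round this cycle with slowly increasing lengths, we obtain $\ell(T)\le\ell(T')$ for \emph{any} two such intervals with $|T|<|T'|$. Since $\ell$ is additive, $\st(\ell(T)/\ell(T'))=|T|/|T'|$.

After a common rescaling and translations, $\tau_1,\tau_2$ therefore become coordinates $(x,y)$ with $\st(x,y)=\zeta$ on $(0,1)^2$.

\smallskip
\emph{Step 4: the chart.}
In these coordinates the curves with $a_1<a<a_2$ are decreasing graphs, and they take every negative slope $z$ at every point. The slope $z$ and the function $F=y''$ are definable, because the $\tau_i'$ are.

For $\sigma$-almost every $t\in(t_1,t_2)$, by \eqref{eq:order}, each curve with $t(a)=t$ is infinitely close to a line of slope $z(t)$. The distribution of $z(t)$ has no atoms. The derivative of such a curve has a standard number of intervals of monotonicity. So every standard arc of it contains a point where $z=z(t)+o(1)$ and $F=o(1)$.

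Apply Lemma \ref{lem:deriv} to the distribution of $(\st x,\st y,z(t))$, which is a product measure by (Z2). We obtain a box of positive measure on which $F=o_*(1)$. A flag with $(\st x,\st y,z(t))$ in this box has slope $z(t)+o(1)$. Indeed, its curve has such a slope at an infinitely close point, by the mean value theorem, and $F$ is infinitesimal. So the box contains a set of flags of positive measure.

The $\tau_i$ need not be definable, so we replace them. Near a flag in the support of this measure, take two base points $p_1,p_2$ from which the nearby points are seen in different directions within the box. Let $z_i(p)$ be the slope at $p_i$ of the curve joining $p_i$ to $p$. The map $(z_1,z_2)$ is definable. Up to $o_*(1)$, it is the corresponding map for straight lines. Composing it with the inverse of the latter gives definable coordinates equal to $(x,y)+o_*(1)$. Describing each curve by its slope and value at a fixed abscissa, we obtain a chart.

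\smallskip
\emph{Step 5: densities.}
Keep the points of $P^*$ and the curves which meet a small box of this chart having positive measure. The points have bounded density, and the curves have finite measure. Discard the curves whose normalized number of flags in the box is less than a small standard $\delta$. A set of flags of positive measure remains.

Let the remaining curves in a square of standard side $r$ have measure $\nu_0$. Their points lie in a strip of area $O(r)$. By \eqref{eq:main}, $\delta\nu_0=O((r\nu_0)^{2/3})$, that is, $\nu_0=O(r^2)$. So the curves have bounded density. By \eqref{eq:main} again, a copy of $\B$ zoomed by $r$ has $\mu$-measure $O(r^4)$. So the flags have bounded density too, and Lemma \ref{lem:blow} completes the proof.
\end{proof}

Starting from a uniform pair, consider all its subpairs that are uniform in some zoom of the chart, at some scale. By saturation, the supremum of their densities is attained. We call a pair attaining it \emph{maximal}. A standard zoom preserves maximality.

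\begin{lemma}\label{lem:max}
Let $(P,Q)$ be maximal, and let $P'\subset P$ and $Q'\subset Q$ be measurable. For almost every $v\in\R^3$, with projections $v_1,v_2$ to the two planes,
\begin{equation}\label{eq:max}
\mu\big(P'\times Q'\mid\st(p,q)=v\big)\le\pi(P'\mid\st p=v_1)^{2/3}\,\nu(Q'\mid\st q=v_2)^{2/3}.
\end{equation}
Every set of flags of positive measure contains three flags on one curve with distinct values of $\st x$, and three flags at one point with distinct values of $\st s$.
\end{lemma}

\begin{proof}
We may take the sets to be internal. If \eqref{eq:max} failed on a set of positive measure, Lemma \ref{lem:blow} would give a uniform subpair of larger density.

For almost every $v$, the inequality holds simultaneously for all Borel conditions on given real-valued labels of the points and curves. Let $h(q)$ be a label. For each $v_2$ its conditional law has only countably many atoms. So \eqref{eq:max} shows that
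\begin{equation}\label{eq:label}
\text{the flags with }\st x=h(q)\text{ form a null set.}
\end{equation}
Given an internal set of flags, take for $h(q)$ the standard part of the least, and then of the greatest, value of $x$ on $q$. This gives the second assertion. The last is symmetric.
\end{proof}

\section{Rigidity}\label{sec:rigid}

Throughout this section $(P,Q)$ is maximal. We consider the flags over $\B$, and their points and curves.

\begin{lemma}\label{lem:linear}
Let internal vectors $(\dot x,\dot y)$ and $(\dot s,\dot b)$ be attached to the points and the curves. Suppose that every flag satisfies
\[
\dot y+\dot b-\tilde s\,\dot x-\tilde x\,\dot s=k(\st(p,q))+o(1),
\]
where $\tilde x=x+o(1)$, $\tilde s=s+o(1)$, and $k$ is continuous on the closure of $\B$. Suppose that $(\dot x,\dot y)$ is finite on a set of positive measure.

Then almost all the vectors are finite. Their standard parts are locally bounded functions $(X,Y)$ of $\st p$ and $(S,B)$ of $\st q$, and
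\begin{equation}\label{eq:pde}
Y+B-sX-xS=k\qquad\text{almost everywhere on }\B.
\end{equation}
If $k=0$, then $(X,Y)$ is a projective vector field.
\end{lemma}

\begin{proof}
Fix a generic $v=(x,s,b)\in\B$. Label the points over $v_1$ by $\st(\dot y-s\dot x)$, and the curves over $v_2$ by $k(v)+\st(x\dot s-\dot b)$. Use the label $\infty$ for infinite vectors.

If a flag has a finite vector at its point and an infinite one at its curve, then $\st(\dot b/\dot s)=x$. Such flags are null by \eqref{eq:label}, and symmetrically. So the two labels of a flag over $v$ agree almost surely.

Partition $\R\cup\{\infty\}$ into finitely many Borel sets, and let $\pi_i,\nu_i$ be their conditional probabilities for the two labels. By \eqref{eq:max} and the Cauchy--Schwarz inequality,
\[
1\le\sum_i(\pi_i\nu_i)^{2/3}\le\max_i(\pi_i\nu_i)^{1/6}.
\]
Hence both labels are almost surely equal to a single value, which depends only on $v$.

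Finiteness is therefore a function of $v_1$ and also a function of $v_2$. Its derivatives along both families of fibers vanish as distributions. These directions and their bracket span $\R^3$, so it is constant on $\B$. Thus almost all vectors are finite. Using two values of $s$, or two values of $x$, we see that their standard parts are functions of $\st p$ and $\st q$ satisfying \eqref{eq:pde}.

The lines through a point $p$ sweep out a region whose area is bounded below, locally uniformly in $p$. The set where $|X|+|Y|>N$ has small area when $N$ is large. So through almost every $p$ there are two lines with well separated slopes, each containing two well separated points outside this set, with \eqref{eq:pde} valid at all six flags. This bounds $(S,B)$ at the two lines, and then $(X,Y)$ at $p$. The argument for $(S,B)$ is symmetric.

If $k=0$, then $(\partial_x+s\partial_y)^2(Y-sX)=0$ for an interval of values of $s$. That is,
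\[
Y_{xx}=0,\qquad X_{xx}=2Y_{xy},\qquad Y_{yy}=2X_{xy},\qquad X_{yy}=0.
\]
The solutions of this system are the projective vector fields.
\end{proof}

A \emph{near-identity change} is an internal change of coordinates on the two planes which differs from the identity by $o_*(1)$. It need not be definable, and it does not affect standard parts.

\begin{lemma}\label{lem:normal}
Let $\eps\ge0$ be infinitesimal. If $A_1,A_2=O_*(\eps)$ near a standard flag, then $\kappa=O_*(\eps)$ near that flag after a near-identity change. Conversely, if $F=O_*(\eps)$ on a box after a near-identity change, then $\omega=O(\eps)$ there.
\end{lemma}

\begin{proof}
The converse follows from Proposition \ref{prop:cartan}(a). For the first assertion, note that the curvature of $\Omega$ is $O_*(\eps)$. Start from the value of $g_0$ at the flag. Integrate $g^{-1}dg=\Omega$ along the $x$-axis, then along the lines in the $y$-direction, and then along those in the $z$-direction. The form $g^{-1}dg-\Omega$ satisfies linear differential equations along these lines, with the curvature as source. So it is $O_*(\eps)$. Also $g=g_0+o_*(1)$.

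Up to $O_*(\eps)$, the point $g\cdot o$ depends only on $p$, and the line $g\cdot\ell$ only on $q$. Evaluate the first at a fixed slope and the second at a fixed abscissa, and use the results as new coordinates. Since $g\cdot o$ lies on $g\cdot\ell$, we get $\kappa=O_*(\eps)$.
\end{proof}

A \emph{linear model} is an internal assignment $p\mapsto p^0=(x^0,y^0)$, $q\mapsto q^0=(s^0,b^0)$ which moves every vertex infinitesimally and satisfies $y^0+b^0=x^0s^0$ for every flag. It need not be injective.

\begin{lemma}\label{lem:model}
Suppose that there is a linear model, and that $\kappa=O_*(\eps)$ on $\B$ after a near-identity change, where $\eps>0$ is infinitesimal. Then, in the new coordinates:
\begin{enumerate}[(a)]
\item there is a projective map $T$, infinitely close to the identity, such that $p-Tp^0=O(\eps)$ for almost every $p$;
\item $\omega=o(\eps)$ on $\B$.
\end{enumerate}
\end{lemma}

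\begin{proof}
Choose $T$ in a small compact neighbourhood of the identity so as to minimize the median $\delta$ of $|p-Tp^0|$. Then $\delta$ is infinitesimal. A set of positive measure contains a projective frame, so $T$ is infinitely close to the identity. Replace the model by its image under $T$. Subtracting the two incidence equations gives
\[
(y-y^0)+(b-b^0)-s(x-x^0)-x^0(s-s^0)=\kappa.
\]

Suppose $\delta/\eps$ is infinite. Divide by $\delta$ and apply Lemma \ref{lem:linear} with $k=0$. Then $\st((p-p^0)/\delta)$ is a projective vector field $\xi$. Applying $\exp(\delta\xi)$ to the model lowers the median to $o(\delta)$, a contradiction. Hence $\delta=O(\eps)$.

Now divide by $\eps$, and apply Lemma \ref{lem:linear} with the smooth function $k=\st(\kappa/\eps)$. This proves (a) and gives \eqref{eq:pde}. In the coordinates $(x,s,b)$ put $L_1=\partial_x$ and $L_2=\partial_s+x\partial_b$. The operator $L_1^2$ annihilates $B-xS$. It takes $Y-sX$ to a cubic polynomial in $s$ whose coefficients are distributions in $(x,y)$, and $L_2$ is differentiation in $s$ at fixed $(x,y)$. Hence $L_2^4L_1^2k=0$.

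On the other hand, $F=\kappa_{xx}$ and $z=s+\kappa_x$. So $A_1=L_2^4L_1^2\kappa+O(\eps^2)=o(\eps)$. By symmetry, $A_2=o(\eps)$.
\end{proof}

To reach a contradiction we need $\omega$ to have a single order of magnitude on some box. This is not automatic for functions like $e^{-1/x}$, and it is the remaining point in the next proof.

\begin{proposition}\label{prop:rigid}
If $\omega\ne0$ everywhere on $\B$, then a maximal pair has no linear model.
\end{proposition}

\begin{proof}
Suppose that it has one. By Lemma \ref{lem:deriv}(a), $\omega$ is monotone in each variable on some box. So there are boxes $U_1,U_2\subset\B$ with
\[
0<\eps:=\sup_{U_1}\omega\le\inf_{U_2}\omega.
\]
Let $\mathcal S\subset\B$ be the union of the boxes on which $\omega=O(\eps)$. We claim that if $v\in\mathcal S$, and $v'\in\B$ lies on the same fiber of either projection, then $v'$ is in the closure of $\mathcal S$.

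By symmetry, assume that $v$ and $v'$ have the same point. After moving both slightly, Lemmas \ref{lem:deriv} and \ref{lem:normal} give a near-identity change with $\kappa=O_*(\eps)$ near $v$. Its first component $\Psi$ is defined on a neighbourhood $N$ of the common point. Apply Lemma \ref{lem:model} after a standard zoom at $v$. Shrinking $N$, we have $\Psi(p)-Tp^0=O(\eps)$ for almost every $p$ over $N$.

Let $y''=H_\Psi(x,y,y')$ be the equation of the preimages of straight lines under $\Psi$. The function $H_\Psi$ is cubic in $y'$. The equation of our curves in the coordinates $\Psi$ has right-hand side $(1+o_*(1))(F-H_\Psi)$. In particular, $F-H_\Psi=O_*(\eps)$ near $v$. Let $H$ be the cubic in $z$ which interpolates $F$ at four standard slopes near that of $v$. Then $H$ is definable, and its coefficients differ from those of $H_\Psi$ by $O_*(\eps)$ near the common point.

By Lemma \ref{lem:max}, every box near $v'$ contains three flags on one curve, with distinct values of $\st x$, whose points satisfy $\Psi(p)-Tp^0=O(\eps)$. The three points $Tp^0$ are collinear. By Rolle's theorem, $F-H_\Psi=O(\eps)$ somewhere on the arc between them, and therefore $F-H=O(\eps)$ there. By Lemma \ref{lem:deriv}, $F-H=O_*(\eps)$ on boxes arbitrarily near $v'$. The same then holds for $F-H_\Psi$, and Lemma \ref{lem:normal} puts these boxes in $\mathcal S$. This proves the claim.

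The closure of $\mathcal S$ in $\B$ is thus a union of fibers of each projection. Any two points of $\B$ are joined by a finite chain of fibers, so $\mathcal S$ is dense. On some box inside $U_2$ we then have $\eps\le\omega=O(\eps)$. Lemmas \ref{lem:deriv}, \ref{lem:normal} and \ref{lem:model}(b) give $\omega=o(\eps)$ on a smaller box, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{lemma}\label{lem:loj}
Let $N$ be large. Suppose that a bipartite graph with at most $N$ vertices has coordinates in $[-3,3]$ such that $|y+b-xs|\le\exp(-\exp(N^2))$ on every edge. Then moving each coordinate by at most $1/N$ makes all these equations exact.
\end{lemma}

\begin{proof}
Place the vector of coordinates in a closed cube of side $1/N$ whose corners lie in $N^{-1}\mathbb Z^{2N}$. Consider the sum of $(y+b-xs)^2$ over the edges. It is a polynomial of degree four in at most $2N$ variables, with integer coefficients of size $N^{O(1)}$. By the bound of Jeronimo, Perrucci and Tsigaridas \cite{JPT}, its minimum on the cube is either zero or at least $\exp(-\exp(O(N)))$. The hypothesis excludes the second possibility.
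\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that (ii) fails. If $\omega$ vanishes on an open subset of a regular piece, then (iii) holds by Proposition \ref{prop:cartan}(c), applied at a flag near which $V$ coincides with that piece. We show that otherwise (i) holds, uniformly in a definable family.

If not, take counterexamples with $c\to0$ and $D_0\to\infty$, and pass to the ultrapower. We obtain a definable $V$ with the same two properties, and a pair with $D$ infinite and
\[
R\ge\Lambda^{-o(1)},\qquad\Lambda=\log\log D.
\]
By Lemma \ref{lem:simple} we may assume that $V$ is a simple piece on which $\omega\ne0$. Lemma \ref{lem:stable} and Proposition \ref{prop:equi} give a uniform subpair in a chart, which we call the \emph{large chart}. Its points and curves over the unit cube form a pair of ratio $\Omega(R)$ and degree at least $D^{1-o(1)}$.

Apply Lemma \ref{lem:small} to this pair, with $K=\Lambda^{1/10}$ and $f=x$. We get a nearly extremal pair with at most $N=\lceil\Lambda^{1/3}\rceil$ vertices, on whose points $x$ varies by at most $\rho=D^{-1/2}$. Apply Lemma \ref{lem:stable} and Proposition \ref{prop:equi} again, and pass to a maximal subpair. Call its chart the \emph{small chart}, with coordinates $(x',y')$ and $(s',b')$.

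Let $\lambda_1=dx/dx'$ along the fibers $q=\mathrm{const}$, and $\lambda_2=ds/ds'$ along the fibers $p=\mathrm{const}$. By Lemma \ref{lem:max}, each box of the small chart contains two flags of our pair on one curve, with distinct values of $\st x'$. The curve is a single arc, so the part between these flags also lies in the large chart. Hence $\lambda_1=O(\rho)$ somewhere on it. In the same way, $\lambda_2=O(1)$ somewhere in each box.

By Lemma \ref{lem:deriv}, both bounds hold throughout some box. The curvature in the large chart is infinitesimal. So, by Proposition \ref{prop:cartan}(a), the curvature in the small chart is $O(\rho)$ on that box. By Lemmas \ref{lem:deriv} and \ref{lem:normal}, after a standard zoom and a near-identity change we have $\kappa=O(\rho)$ on $\B$.

Now $\rho=\exp(-e^\Lambda/2)$ and $N^2=o(\Lambda)$. Thus Lemma \ref{lem:loj} provides a linear model. This contradicts Proposition \ref{prop:rigid}.
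\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lines}]
It suffices to show that a nearly extremal configuration of lines has a subconfiguration of the required kind with $D^{-o(1)}I$ incidences. After a rotation no line is vertical, and the relation $y+b=xs$ is a simple piece.

Consider the projective coordinates of all points of $P$ with respect to all frames in $P$. Choose an internal derivation $\partial$ of $\sR$ which vanishes on no transcendental number in this finite set, where transcendence is understood internally. Differentiating the incidence equations shows that the tangent vectors $\partial p$ and $\partial q$ preserve every incidence to first order. This property does not depend on the coordinates.

Pass to a maximal subpair, using Lemma \ref{lem:stable} and Proposition \ref{prop:equi}. As $\omega=0$, Lemma \ref{lem:normal} with $\eps=0$ gives coordinates in which $\kappa=0$ on $\B$. The projective vector fields in these coordinates are the same as in the original ones, since both are the infinitesimal symmetries of the relation.

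Choose a projective vector field $\xi$ minimizing the median $\delta$ of $|\partial p-\xi(p)|$ in the maximum norm. Suppose $\delta>0$. Subtract $\xi$ and its dual field, divide by $\delta$, and apply Lemma \ref{lem:linear}. This gives a projective field with median $o(\delta)$, which is impossible. So $\partial p=\xi(p)$ on a set $P'$ of positive measure.

The set $P'$ contains a frame, and $\partial$ annihilates the projective coordinates of the points of $P'$ in that frame. These coordinates are therefore algebraic. So are those of the lines containing two points of $P'$. By Lemma \ref{lem:max}, the resulting subconfiguration has a set of flags of positive measure. Since the scale is moderate, it has at least $D^{-o(1)}I$ incidences.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:norm}]
By strict convexity the relation contains no product. The translates of a smooth arc with nonzero curvature solve an equation $y''=\phi(y')$, and the dual curves solve the same equation up to a reflection. So $\omega$ vanishes on an open set exactly when $\phi$ is a polynomial of degree at most three on some interval.

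Under linear changes of coordinates such a $\phi$ transforms, up to a scalar, as a binary cubic form. The four types of nonzero real binary cubics are represented by $2$, $z$, $z(1-z)$ and $-(1+z^2)$. Up to affine maps, the corresponding solutions are the four listed curves. Apply Proposition \ref{prop:cartan}(c) if such an arc occurs, and the proof of Theorem \ref{thm:main} if it does not.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
Use finitely many semi-algebraic charts in which geodesics are straight. The distance relations form a semi-algebraic family, and none contains a product. Apart from trivial cases, the circles in question have constant geodesic curvature $k\ne0$. So they solve
\[
y''=\pm k\,g(1,y')^{3/2}/\sqrt{\det g},
\]
where $g$ is the metric. Since $\frac{d^4}{dz^4}(1+z^2)^{3/2}=9(1+z^2)^{-5/2}$, we have $A_1\ne0$. The proof of Theorem \ref{thm:main} now applies, uniformly in the distance.
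\end{proof}

\end{document}
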